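\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{{\it Proof.\quad}}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\ch}{{\bf ch}}
\newcommand{\ind}{{\rm index}}
\newcommand{\sign}{{\rm sign}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\cC}{{\cal C}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}

\title{The generalized Maslov index of a limit sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This note is about families of Lagrangian subspaces which are parametrized by the sphere at infinity of a hyperbolic manifold, and which are invariant under a representation of its fundamental group. The Maslov index of three Lagrangian subspaces occurs in Wall's formula \cite{wall} for the non-additivity of the signature. Bunke-Koch \cite{bk} extended it to families by means of $\eta$-forms and identified the result with the Chern character of a virtual bundle. The classical index is bounded by the dimension of the Lagrangian subspaces. This elementary estimate underlies the Milnor-Wood inequality and the theory of maximal representations of surface groups, see \cite{biw}.

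We prove a sharp estimate for the higher components of the Maslov index. It is not a fact of linear algebra: it fails for spheres of pairwise transverse Lagrangian subspaces, but it holds as soon as the sphere is invariant under a lattice. As a consequence we determine the homotopy classes of the limit maps and the signatures of all Lagrangian Anosov representations of even-dimensional hyperbolic spin manifolds. For surfaces the corresponding list was recently obtained by Kassel-Nolte \cite{kn}, Theorem~C. In higher dimensions Evans-Riestenberg \cite{er} constructed many transverse spheres in flag manifolds and raised the problem of deciding which of these are limit sets. Our estimate gives a new obstruction of this kind in the Lagrangian Grassmannian.

Let $V=V^+\oplus V^-$, $V^\pm=\C^l$, carry the standard hermitean form $h$ of index $(l,l)$, and let $G=U(l,l)$ be its isometry group. By $\Lambda\cong U(l)$ we denote the space of Lagrangian subspaces of $V$. A continuous map $\xi:S^{2k-1}\to\Lambda$ has a degree $\mu(\xi)\in\pi_{2k-1}(U)=\Z$. We call $\xi$ {\em transverse} if $\xi(x)\cap\xi(y)=0$ for $x\neq y$. In this case $\pm2\mu(\xi)$ is the generalized Maslov index of the triples $(\xi(x),\xi(p),\xi(q))$ with $p,q$ fixed (Lemma \ref{maslov}). We view $S^{2k-1}$ as the boundary of the hyperbolic space $H^{2k}$. Sums of spinor representations give homomorphisms $\rho_{a,b}:Spin_0(2k,1)\to G$ and transverse equivariant maps $\xi_{a,b}$, where $a,b\ge0$ and
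\begin{equation}\label{ab}
l=2^{k-1}(a+b)\ ,\qquad \mu(\xi_{a,b})=a-b\ .
\end{equation}
The following theorem says that, up to homotopy, lattices have no other limit maps.

\begin{theorem}\label{main}
Let $\Gamma\subset SO_0(2k,1)$ be a lattice, not necessarily cocompact. Let $\rho:\Gamma\to U(l,l)$ be any homomorphism, and let $\xi:S^{2k-1}\to\Lambda$ be continuous and $\rho$-equivariant.\\
{\bf (1)}\ \ We have $2^{k-1}|\mu(\xi)|\le l$.\\
{\bf (2)}\ \ If $\xi$ is transverse, then $\xi$ is homotopic to $\xi_{a,b}$ for a unique pair $(a,b)$.\\
{\bf (3)}\ \ Assume that $M=\Gamma\backslash H^{2k}$ is a closed manifold. If $E=E^+\oplus E^-$ is a splitting of the flat bundle of $\rho$ into a positive and a negative subbundle, then
$$\ch(E^+)-\ch(E^-)=\mu(\xi)\,e(TM)\ ,\qquad \sign(M,E)=\pm2^k\mu(\xi)\chi(M)\ .$$
\end{theorem}

Here $\sign(M,E)$ is the signature of the intersection form on $H^k(M,E)$, and the sign depends only on conventions. For cocompact $\Gamma$ the representation $\rho$ is called {\em Lagrangian Anosov} if the quotient of the $l$-th and the $(l+1)$-st singular value of $\rho(\gamma)$ grows exponentially in the word length of $\gamma$. Such a representation has a continuous transverse equivariant limit map into $\Lambda$, see \cite{gw}, \cite{bps}.

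\begin{kor}\label{anosov}
Let $M$ be a closed hyperbolic spin manifold of dimension $2k$. Then $\pi_1(M)$ has a Lagrangian Anosov representation in $U(l,l)$ iff $l=2^{k-1}m$ for an integer $m$. The signatures of these representations are exactly the numbers
$$2^k(m-2b)\chi(M)\ ,\qquad b=0,\dots,m\ .$$
\end{kor}

For $k=1$ every transverse circle satisfies (1), equivariant or not. In all higher dimensions the lattice is essential, and a cocompact group of symmetries is not enough.

\begin{theorem}\label{exotic}
Let $k\ge2$, $m\ge2$, and $l=2^{k-1}m$. There is a transverse map $\xi:S^{2k-1}\to\Lambda$ with $\mu(\xi)=m^2$ which is equivariant under the group $\R^{2k-1}\rtimes\R_{>0}$ acting simply transitively on $H^{2k}$. This map is not homotopic to a map which is equivariant under a lattice. No non-empty open part of its image is contained in the image of a transverse map $S^{2k-1}\to\Lambda$ which is equivariant under a lattice.
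\end{theorem}

To prove Theorem \ref{main} we regard $\xi$ as a symbol on $M$. We then obtain $2^k\mu(\xi)\chi(M)$ as the index of a twisted signature operator. As in \cite{bk}, Lagrangian subspaces serve as local boundary conditions, here at the cusps. The index is at most the middle Betti number, up to a boundary term. The use of this estimate for flat hermitean bundles goes back to Lusztig \cite{lusztig}, Meyer \cite{meyer}, and Gromov \cite{gromov96}; for its relation with the Milnor-Wood inequality on surfaces see \cite{kpw}. It becomes sharp in a tower of coverings because of the theorems of Jaikin-Zapirain \cite{jaikin} and Boschheidgen-Jaikin-Zapirain \cite{bj} on twisted $L^2$-Betti numbers, which are the deepest results that we use. We do not prove the converse statement, known for surfaces \cite{biw}, that a representation with extremal signature is discrete.

\section{Definition of $\mu(\xi)$}

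Let $J=\pm1$ on $V^\pm$, so that $h(x,y)=(Jx,y)$. The hermitean symplectic form of \cite{bk} is $\Omega=ih$. A Lagrangian subspace is an $l$-dimensional subspace on which $h$ vanishes. It is the graph $L_u$ of a unitary $u:V^+\to V^-$, and $L_u\cap L_{u'}=0$ iff $u-u'$ is invertible. Thus a continuous map $\xi:S^{2k-1}\to\Lambda$ is the same as a map $u:S^{2k-1}\to U(l)$. It defines a difference bundle $[V^+,V^-,u]\in K^0(D^{2k},S^{2k-1})$.

\begin{ddd}
$$\mu(\xi):=\mu(u):=\langle\ch[V^+,V^-,u],[D^{2k},S^{2k-1}]\rangle\in\Z\ .$$
\end{ddd}

The number $\mu$ is additive for direct sums. Since $G$ is connected, $\mu(g\xi)=\mu(\xi)$ for $g\in G$. If $l\ge k$, then by Bott's theorem $\mu(\xi)$ determines the homotopy class of $\xi$.

We shall use the following chart of $\Lambda$. If $L_u$ is transverse to $L_1$, then $X=i(1+u)(1-u)^{-1}$ is hermitean, and $u=(X-i)(X+i)^{-1}$. Write the elements of $V$ as $(w+v,w-v)$ with $v,w\in\C^l$. Then $L_1=\{v=0\}$ and $L_u=\{w=-iXv\}$. Two subspaces of the chart are transverse iff the difference of the corresponding matrices is invertible. For hermitean $B$ and $t>0$ the maps
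\begin{equation}\label{affine}
(v,w)\mapsto(v,w-iBv)\ ,\qquad (v,w)\mapsto(t^{-1/2}v,t^{1/2}w)
\end{equation}
belong to $G$ and fix $L_1$. They act on the chart by $X\mapsto X+B$ and $X\mapsto tX$.

Let $Y$ be a continuous map from $S^{2k-2}$ to the invertible hermitean matrices, and let $P_Y$ be its positive eigenbundle. We set
$$c(Y):=\langle\ch(P_Y),[S^{2k-2}]\rangle\ ,$$
where for $k=1$ we take the difference of the ranks at the two points. On the suspension $S^{2k-1}$ of $S^{2k-2}$ we have the unitary valued map
$$u_Y(\omega,\phi):=\exp(-i\phi\,\sgn Y(\omega))\ ,\qquad \phi\in[0,\pi]\ .$$
Multiplication by $e^{-is\phi}$, $s\in[0,1]$, deforms $u_Y$ to the map which is $e^{-2i\phi}$ on $P_Y$ and $1$ on $P_Y^\perp$. This is the image of $P_Y$ under the Bott map. Hence
\begin{equation}\label{bott}
\mu(u_Y)=\pm c(Y)\ ,
\end{equation}
with a sign depending only on $k$.

We recall the Maslov index of a family of pairwise transverse triples of Lagrangian subspaces $(L,L',L'')$. Write $x\in L$ as $x'+x''$ with $x'\in L'$, $x''\in L''$. The form $Q(x)=\Omega(x',x'')$ splits $L$ into a positive and a negative subbundle $L^\pm$. By \cite{bk}, Theorem 1.1, the class defined by the three $\eta$-forms is
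$$\tau(L,L',L'')=\ch(L^+)-\ch(L^-)\ .$$
For families which are only continuous we take this as the definition.

\begin{lem}\label{maslov}
Let $\xi$ be transverse and $p\neq q$. The value of $\tau(\xi(\cdot),\xi(p),\xi(q))$ on a generator of $\tilde H_{2k-2}(S^{2k-1}\setminus\{p,q\},\Z)$ is $\pm2\mu(\xi)$.
\end{lem}

\proof
We identify $S^{2k-1}$ with $\R^{2k-1}\cup\{\infty\}$ such that $p=0$ and $q=\infty$. After applying an element of $G$ we have $\xi(\infty)=L_1$, and $\xi$ is given in the chart by a map $X$ with $X(0)=0$. The matrices $X(x)-X(y)$, $x\neq y$, are invertible, and $X(x)^{-1}\to0$ as $x\to\infty$. In the coordinate $v$ the form $Q$ on $\xi(x)$ is $\pm2(X(x)v,v)$. So the value in question is $\pm2c(X)$, where $X$ is restricted to any round sphere with centre $0$. It remains to show that
\begin{equation}\label{muc}
\mu(\xi)=\pm c(X)\ .
\end{equation}

For $x\neq0,\infty$ we have $u(x)=\exp(-2i\arctan X(x)^{-1})$. Write $x=r\omega$ with $|\omega|=1$, put $\phi(r)=2\arctan(1/r)$, and consider
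$$B_s(x):=2(1-s)\arctan X(x)^{-1}+s\,\phi(r)\,\sgn X(x)\ ,\qquad s\in[0,1]\ .$$
Uniformly in $s$ we have $B_s(x)\to0$ as $x\to\infty$, and $B_s(x)-\pi\,\sgn X(x)\to0$ as $x\to0$. Hence $\exp(-iB_s)$ is a homotopy of maps defined on the whole sphere. The further homotopy $\exp(-i\phi(r)\,\sgn X(r^{1-s}\omega))$ ends at $u_X$. Now (\ref{muc}) follows from (\ref{bott}).
\hB

\noindent\underline{Example:}
Let $S=S^+\oplus S^-$ be the complex spinor module of $\R^{2k}$, so $\dim S^\pm=2^{k-1}$. We write the Clifford multiplication by odd hermitean matrices $\gamma(y)$ with $\gamma(y)^2=|y|^2$. The grading defines $J$ and $h$. The matrices $\gamma(y)/2$ and their commutators span a copy of $so(2k,1)$ in the Lie algebra of $G$. This gives the spinor representation of $Spin_0(2k,1)$.

For $|y|=1$ let $\xi(y)$ be the $(+1)$-eigenspace of $\gamma(y)$. It is the graph of $\gamma(y):S^+\to S^-$. Being the attracting subspace of $\exp(t\gamma(y)/2)$, it is fixed by the stabilizer of the boundary point $y$. Thus $\xi$ is equivariant. It is transverse because $\gamma(y)-\gamma(y')=\gamma(y-y')$. By \cite{abs} its difference bundle generates $K^0(D^{2k},S^{2k-1})$, so $\mu(\xi)=\pm1$. If we replace $h$ by $-h$, then $u$ is replaced by $u^{-1}$ and $\mu$ changes its sign. We define $\rho_{a,b}$ and $\xi_{a,b}$ as the sum of $a$ copies with $\mu=1$ and $b$ copies with $\mu=-1$. This gives (\ref{ab}).

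If $g$ moves the origin of $H^{2k}$ by the distance $t$, then $\rho_{a,b}(g)$ has the singular values $e^{t/2}$ and $e^{-t/2}$, each with multiplicity $l$. So the restriction of $\rho_{a,b}$ to a cocompact lattice of $Spin_0(2k,1)$ is Lagrangian Anosov.
\medskip

The next lemma adapts the method of Adams-Lax-Phillips \cite{alp}.

\begin{lem}\label{parity}
If $\xi$ is transverse, then $l\equiv2^{k-1}\mu(\xi)$ modulo $2^k$.
\end{lem}

\proof
Let $X$ be as in the preceding proof. The homotopy $X(\omega)-X(-s\omega)$, $s\in[0,1]$, consists of invertible matrices and ends at an odd map $Y$. By (\ref{muc}) we have $c:=c(Y)=\pm\mu(\xi)$, and the sign does not affect the assertion. Since $Y$ is odd,
\begin{equation}\label{odd}
P_Y(\omega)\oplus P_Y(-\omega)=\C^l\ .
\end{equation}
For $k=1$ this gives $c\equiv l$ modulo $2$.

Let $k\ge2$. Then $[P_Y]=l/2+c\beta$, where $\beta$ is the generator of $\tilde K^0(S^{2k-2})$ with $\langle\ch(\beta),[S^{2k-2}]\rangle=1$. Let $\pi:S^{2k-2}\to\R P^{2k-2}$ be the double covering and $\lambda$ the associated complex line bundle. We have $\pi_*1=1+\lambda$, and $\pi_*P_Y$ is trivial by (\ref{odd}). Therefore
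$$\frac l2(\lambda-1)+c\,\pi_*\beta=0\ .$$
One of the maps $\xi_{1,0}$, $\xi_{0,1}$ has $c=1$. Applying the identity to this map we find $\pi_*\beta=-2^{k-2}(\lambda-1)$. It follows that $(l/2-2^{k-2}c)(\lambda-1)=0$. By \cite{adams}, Theorem 7.3, the order of $\lambda-1$ in $K^0(\R P^{2k-2})$ is $2^{k-1}$.
\hB

\section{The index problem}

Let $N$ be a compact oriented manifold of dimension $2k$, possibly with boundary. Let $(E,\nabla)$ be a flat bundle on $N$ with a parallel hermitean form $h$ of index $(l,l)$, and let $L\subset E_{|\partial N}$ be a flat Lagrangian subbundle. We choose an $h$-orthogonal splitting $E=E^+\oplus E^-$ into a positive and a negative subbundle. Then $L$ is the graph of a unitary $u_L:E^+_{|\partial N}\to E^-_{|\partial N}$, and we obtain
$$[E,L]:=[E^+,E^-,u_L]\in K^0(N,\partial N)\ .$$
Let $\hat L$ be the multiplicative class of the power series $(x/2)/\tanh(x/2)$. We write $b_j$ for the dimension of the $j$-th cohomology.

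\begin{prop}\label{index}
The number $s(E,L):=2^k\langle\hat L(TN)\,\ch[E,L],[N,\partial N]\rangle$ satisfies
$$|s(E,L)|\le b_k(N,E)+b_{k-1}(\partial N,E/L)\ .$$
\end{prop}

\noindent\underline{Remark:}
If $N$ is closed, then $s(E,L)=\pm\sign(N,E)$ by the signature theorem of Lusztig \cite{lusztig} and Meyer \cite{meyer}, and the proposition is immediate. The boundary is needed for lattices which are not cocompact. Because the boundary condition is local, no $\eta$-invariant occurs.
\medskip

\proof
We choose a Riemannian metric on $N$. We may assume that the metric and the splitting of $E$ are of product form on a collar. Let $J=\pm1$ on $E^\pm$, and give $E$ the positive definite metric $g=h(J\cdot,\cdot)$. The $g$-orthogonal complement of $L$ is $L':=JL$.

Let $d$ be the differential of the flat bundle $E$ and $D=d+d^*$. We impose on a form $\alpha\in\Omega(N,E)$ the following condition along $\partial N$:
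\begin{equation}\label{bc}
\alpha_{\rm tan}\mbox{ has values in }L\ ,\qquad \alpha_{\rm nor}\mbox{ has values in }L'\ .
\end{equation}
This is the absolute boundary condition for the $L$-component and the relative one for the $L'$-component. The off-diagonal part of $D$ has order zero. Hence the problem is elliptic and selfadjoint, and its solutions are smooth.

Let $z_N$ be the usual involution of $\Lambda^*T^*N\otimes\C$ defined by the Hodge star, and set $z=z_N\otimes J$. Since $h$ is parallel, the $g$-adjoint of the connection $\nabla$ is $J\nabla J$. This gives $d^*=-zdz$, so $z$ anticommutes with $D$. Moreover $z$ preserves (\ref{bc}), because $z_N$ interchanges the tangential and the normal part while $J$ interchanges $L$ and $L'$. We set
$$\ind(D):={\rm tr}\,(z_{|\ker D})\ .$$
The proposition follows from the next two lemmas.

\begin{lem}
$|\ind(D)|\le b_k(N,E)+b_{k-1}(\partial N,E/L)$.
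\end{lem}

\proof
Let $\cC\subset\Omega(N,E)$ consist of the forms whose pull-back to $\partial N$ has values in $L$. Since $L$ is flat, we have an exact sequence of complexes
$$0\to\cC\to\Omega(N,E)\to\Omega(\partial N,E/L)\to0\ .$$
It shows that $\dim H^k(\cC)\le b_k(N,E)+b_{k-1}(\partial N,E/L)$.

Let $\alpha\in\ker D$. By (\ref{bc}) we have $\alpha\in\cC$, and Green's formula gives $(d\beta,\alpha)=(\beta,d^*\alpha)$ for all $\beta\in\cC$. Taking $\beta=d\alpha$ we find $d\alpha\perp d^*\alpha$, and so $d\alpha=d^*\alpha=0$. In particular $\ker D$ is graded by the form degree. If $\alpha=d\beta$ with $\beta\in\cC$, then $(\alpha,\alpha)=(\beta,d^*\alpha)=0$. Thus $\ker D$ embeds into $H^*(\cC)$. The involution $z$ sends degree $j$ to degree $2k-j$, so only degree $k$ contributes to its trace.
\hB

\begin{lem}
$\ind(D)=\pm s(E,L)$.
\end{lem}

\proof
Choose unitary connections $\nabla^\pm$ on $E^\pm$ which are of product form on the collar and correspond to each other under $u_L$ there. Let $D_0$ be the signature operator twisted with $\nabla^+\oplus\nabla^-$, subject to (\ref{bc}). It anticommutes with $z$ and differs from $D$ by a bundle endomorphism. Hence $\ind(D_0)=\ind(D)$.

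Let $Z=N\cup\bar N$ be the double of $N$, where $\bar N$ has the opposite orientation. Let $\theta$ be the involution of $E_{|\partial N}$ which is $1$ on $L$ and $-1$ on $L'$. It is unitary, it is parallel for $\nabla^+\oplus\nabla^-$, and it anticommutes with $J$. We glue two copies of $E$ by $\theta$. The resulting bundle $F\to Z$ has a unitary connection and a parallel grading, equal to $J$ on $N$ and to $-J$ on $\bar N$. Let $D_Z$ be the signature operator twisted with the graded bundle $F$.

The reflection of $Z$ lifts to $F$, and over $\partial N$ the lift is $\theta$. It reverses both the orientation and the grading of $F$. So it commutes with $D_Z$ and with the total grading. An invariant element of $\ker D_Z$ restricts to a solution on $N$ which satisfies (\ref{bc}). Conversely, such a solution extends by reflection to a continuous and piecewise smooth form on $Z$. This form is a weak solution and therefore smooth. In the same way the anti-invariant part of $\ker D_Z$ corresponds to the condition (\ref{bc}) with $L$ and $L'$ interchanged. The two boundary value problems are conjugate under $J$, which commutes with $D_0$ and $z$. We conclude that $\ind(D_Z)=2\,\ind(D_0)$.

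By the Atiyah-Singer theorem \cite{as}
$$\ind(D_Z)=\pm2^k\int_Z\hat L(TZ)\,(\ch(F^+)-\ch(F^-))\ .$$
The two halves of $Z$ contribute equally. On $N$ the form $\ch(\nabla^+)-\ch(\nabla^-)$ vanishes near $\partial N$ and represents $\ch[E,L]$. Hence $\ind(D_Z)=\pm2s(E,L)$. This proves the lemma and Proposition \ref{index}.
\hB

\section{The values of $\mu(\xi)$}

Let $M$ be a connected oriented Riemannian manifold of dimension $2k$. We assume that $M$ is either closed with non-positive sectional curvature, or complete hyperbolic of finite volume. The group $\Gamma=\pi_1(M)$ acts on the sphere at infinity $S^{2k-1}$ of $\tilde M$. By $b_j^{(2)}(M)$ we denote the $L^2$-Betti numbers of $\tilde M$.

\begin{prop}\label{mw}
Assume that $\Gamma$ is residually finite. If $\rho:\Gamma\to G$ is a homomorphism and $\xi:S^{2k-1}\to\Lambda$ is continuous and $\rho$-equivariant, then
$$2^{k-1}\,|\mu(\xi)|\,|\chi(M)|\le l\,b_k^{(2)}(M)\ .$$
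\end{prop}

\proof
We argue in two steps.
\begin{enumerate}
\item We compute the number $s(E,L)$ of Proposition \ref{index} from $\xi$.
\item We apply that proposition to a tower of finite coverings and pass to the limit.
\end{enumerate}

If $M$ is closed, let $N=M$. Otherwise let $N$ be obtained by cutting off the cusps along horospheres. Let $E=\tilde M\times_\Gamma V$. A component of $\partial N$ belongs to a parabolic fixed point $p$, and $\xi(p)$ is invariant under the stabilizer of $p$. In this way $\xi$ defines a flat Lagrangian subbundle $L\subset E_{|\partial N}$.

Let $SN\subset DN$ be the unit sphere bundle and the unit disc bundle of $TN$. Lift a vector $y\in S_xN$ to $\tilde M$, and let $y_\infty$ be the endpoint of its geodesic ray. By equivariance $\xi(y_\infty)$ gives a well-defined Lagrangian subspace of $E_x$. It is the graph of a unitary $\sigma(y):E^+_x\to E^-_x$ which depends continuously on $y$. We obtain a symbol class
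$$[\sigma]:=[E^+,E^-,\sigma]\in K^0(DN,SN)\ .$$
By the Thom isomorphism $\ch[\sigma]=U\cup a$, where $U$ is the Thom class of $TN$ and $a\in H^{even}(N,\Q)$. On each fibre $y\mapsto y_\infty$ is an orientation preserving homeomorphism onto $S^{2k-1}$, and the splitting of $E_x$ differs from that of $V$ by an element of $G$. Hence the component of $a$ in degree zero is $\mu(\xi)$.

Let $\nu:N\to DN$ be a vector field which equals the outer unit normal on $\partial N$. The ray of this normal ends at the parabolic fixed point. So $\sigma(\nu)=u_L$ on $\partial N$, and $\nu^*[\sigma]=[E,L]$. The relative Euler class $\nu^*U\in H^{2k}(N,\partial N)$ has top degree. It follows that
\begin{equation}\label{euler}
\ch[E,L]=\mu(\xi)\,\nu^*U\ .
\end{equation}
By the Poincar\'e-Hopf theorem we get
\begin{equation}\label{s}
s(E,L)=2^k\mu(\xi)\chi(M)\ .
\end{equation}

For the second step choose a decreasing sequence of normal subgroups $\Gamma_n\subset\Gamma$ of finite index $d_n$ with trivial intersection. Let $N_n\to N$ be the corresponding coverings. The map $\xi$ is equivariant for each $\Gamma_n$. Thus (\ref{s}) and Proposition \ref{index} give
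\begin{equation}\label{tower}
2^k\,|\mu(\xi)|\,|\chi(M)|\le\frac{b_k(N_n,E)}{d_n}+\frac{b_{k-1}(\partial N_n,E/L)}{d_n}\ .
\end{equation}

Each component of $\partial N_n$ is finitely covered by a torus. By the transfer it contributes at most $l\binom{2k-1}{k-1}$ to $b_{k-1}(\partial N_n,E/L)$. A component of $\partial N$ with fundamental group $\Delta\subset\Gamma$ is covered by $d_n/[\Delta:\Delta\cap\Gamma_n]$ components of $\partial N_n$. Since $\Delta$ is infinite, the second term in (\ref{tower}) tends to zero.

For the first term we use two theorems on the von Neumann rank $\rk_\Gamma(A)$ of a matrix $A$ over $\C[\Gamma]$. They hold for sofic groups, and in particular for residually finite ones.
\begin{itemize}
\item If $A_n$ is the operator induced by $A$ on copies of $\C[\Gamma/\Gamma_n]$, then $\rk_\C(A_n)/d_n$ converges to $\rk_\Gamma(A)$ (\cite{jaikin}, Theorem 1.3).
\item Let $\kappa:\Gamma\to GL_r(\C)$ be any homomorphism, and let $A^\kappa$ be obtained from $A$ by the substitution $\gamma\mapsto\kappa(\gamma)\gamma$. Then $\rk_\Gamma(A^\kappa)=r\,\rk_\Gamma(A)$ (\cite{bj}, Theorem 1.1).
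\end{itemize}
Fix a triangulation of $N$. The boundary operators of its universal covering are matrices $A$ over $\Z[\Gamma]$. The twisted Betti numbers of $N_n$ are computed from the operators $(A^\kappa)_n$, where $\kappa$ is the monodromy of $E$ and $r=2l$. The two theorems give
$$\lim_{n\to\infty}\frac{b_k(N_n,E)}{d_n}=2l\,b_k^{(2)}(M)\ .$$
Together with (\ref{tower}) this proves the proposition.
\hB

{\it Proof of Theorem \ref{main}.}\quad
By Selberg's lemma we can assume that $\Gamma$ is torsion-free. It is finitely generated and linear, hence residually finite. For $M=\Gamma\backslash H^{2k}$ we have $b_j^{(2)}(M)=0$ if $j\neq k$, and $b_k^{(2)}(M)=|\chi(M)|>0$. This is due to Dodziuk \cite{dodziuk}; for the passage to finite volume see Cheeger-Gromov \cite{cg}. So Proposition \ref{mw} gives (1).

Let $\xi$ be transverse. By Lemma \ref{parity} we have $l=2^{k-1}m$ with $m\equiv\mu(\xi)$ modulo $2$. By (1) the integers $a=(m+\mu(\xi))/2$ and $b=(m-\mu(\xi))/2$ are non-negative, and they form the only solution of (\ref{ab}) with $a-b=\mu(\xi)$. Since $l\ge2^{k-1}\ge k$, the maps $\xi$ and $\xi_{a,b}$ are homotopic. This is (2). Assertion (3) follows from (\ref{euler}), (\ref{s}), and the remark after Proposition \ref{index}.
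\hB

{\it Proof of Corollary \ref{anosov}.}\quad
The restrictions on $l$ and on the signature follow from Theorem \ref{main}, (2) and (3), applied to the limit map. A spin structure on $M$ lifts $\Gamma$ to $Spin_0(2k,1)$. The restrictions of $\rho_{m-b,b}$ to this lift realize all the values.
\hB

\noindent\underline{Remark:}
The same proofs give the three assertions of Theorem \ref{main} for every closed oriented non-positively curved $M$ with residually finite fundamental group and $b_k^{(2)}(M)=|\chi(M)|\neq0$. This includes the closed even-dimensional locally symmetric spaces of negative curvature \cite{borel}. The condition on $b_k^{(2)}$ also holds for closed K\"ahler manifolds of negative sectional curvature \cite{gromov91}. If $\rho$ is Anosov, then it is faithful, and residual finiteness is automatic.
\medskip

We now construct the spheres of Theorem \ref{exotic}. By a {\em pencil} we mean a linear map $X$ from $\R^{2k-1}$ to the hermitean $l\times l$ matrices such that $X(x)$ is invertible for $x\neq0$. In the chart of Section 2 it defines a map $\xi_X:\R^{2k-1}\to\Lambda$. We extend this map continuously by $\xi_X(\infty)=L_1$. Then $\xi_X$ is transverse, and by (\ref{affine}) it is equivariant under $\R^{2k-1}\rtimes\R_{>0}$. By (\ref{muc}) we have $\mu(\xi_X)=\pm c(X)$.

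\begin{lem}\label{pencil}
For $k\ge2$ and $m\ge1$ there is a pencil with $l=2^{k-1}m$ and $|c(X)|=m^2$.
\end{lem}

\proof
For $k=2$ we use the example of a spin in a magnetic field, see Berry \cite{berry}. Let $S_1,S_2,S_3$ be the hermitean generators of the irreducible representation of $SU(2)$ of dimension $2m$, and set $X(x)=\sum x_jS_j$. On the unit sphere $X$ has the simple eigenvalues $\pm\frac12,\pm\frac32,\dots,\pm\frac{2m-1}2$. The eigenline for the eigenvalue $j/2$ is the homogeneous line bundle of weight $j$ on $SU(2)/U(1)$. With a suitable orientation its Chern number is $j$. Hence $|c(X)|=1+3+\dots+(2m-1)=m^2$.

To pass from $k$ to $k+1$ we set
$$X'(x,s,t):=\left(\begin{array}{cc}t&X(x)-is\\X(x)+is&-t\end{array}\right)\ .$$
Its square is $X(x)^2+s^2+t^2$, so $X'$ is a pencil of size $2l$. On the hemispheres $t\ge0$ and $t\le0$ the bundle $P_{X'}$ projects isomorphically onto the first and the second summand, respectively. The clutching function is the unitary part of $X(x)+is$. It is homotopic to $|x|\,\sgn X(x)+is$. With $|x|=\sin\phi$ and $s=\cos\phi$ this is the map $iu_X$. By (\ref{bott}) we get $c(X')=\pm\mu(u_X)=\pm c(X)$.
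\hB

{\it Proof of Theorem \ref{exotic}.}\quad
Take $X$ from Lemma \ref{pencil}. After replacing $X$ by $-X$ if necessary we have $\mu(\xi_X)=m^2>m$. By Theorem \ref{main}, (1), no map homotopic to $\xi_X$ is equivariant under a lattice.

Suppose that $\xi'$ is transverse and that its image contains $\xi_X(W)$ for a non-empty open set $W$. Then $\iota=\xi'^{-1}\circ\xi_X:W\to S^{2k-1}$ is continuous and injective, hence an open embedding. Choose $p\neq q$ in $W$ and a small sphere $\Sigma$ around $p$. Then $\iota(\Sigma)$ generates the homology of $S^{2k-1}\setminus\{\iota(p),\iota(q)\}$ in degree $2k-2$. The two families of triples over $\Sigma$ and $\iota(\Sigma)$ coincide. Lemma \ref{maslov} gives $|\mu(\xi')|=m^2$, so $\xi'$ is not equivariant under a lattice.
\hB

\noindent\underline{Example:}
For lattices which are not cocompact Theorem \ref{main} restricts the monodromy at a single cusp. Let $\xi$ be transverse and $\rho$-equivariant, let $\infty$ be a cusp of $\Gamma$, and assume that $\xi(\infty)=L_1$. Let $\Delta\subset\R^{2k-1}$ be the lattice of translations in $\Gamma$. Suppose that $\rho(\delta)$, $\delta\in\Delta$, acts on the chart as the translation by $X(\delta)$, where $X$ is a pencil. In the chart the difference of $\xi$ and $X$ is periodic, hence bounded. Applying (\ref{muc}) on a large sphere we find $\mu(\xi)=\pm c(X)$. Therefore
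$$2^{k-1}|c(X)|\le l\ .$$
For instance, the spin $3/2$ matrices define a unipotent representation of $\Z^3$ in $U(4,4)$ with $|c(X)|=4$. It does not occur in this way at a cusp of any hyperbolic $4$-manifold of finite volume.
\medskip

\noindent\underline{Remark:}
Two questions remain open. The first is whether Theorem \ref{main} holds for the Anosov representations of all closed negatively curved manifolds of dimension $2k$. By Proposition \ref{mw} a counterexample would contradict the Hopf conjecture or the Singer conjecture. The second is whether for $k\ge2$ a representation with $|\sign(M,E)|=2l|\chi(M)|$ must be discrete, or even Anosov.

\end{document}
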